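\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}

\title{Linearization of vector fields on the torus with half the classical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Arnold--Moser linearization theorem on the $d$-torus holds, for most frequencies, under perturbations that are small in $H^s$ with $s>d/2$. This halves the number of derivatives in earlier results and admits vector fields that are not Lipschitz. The exponent $d/2$ is optimal. The proof combines spectral averaging for transport operators with a Newton scheme in norms weighted by the small divisors.
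\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and related work}

We consider vector fields $\omega+f$ on the torus $\T^d=\R^d/(2\pi\Z)^d$, $d\ge 2$, where the \emph{drift} $\omega\in\R^d$ is constant and the perturbation $f$ has limited smoothness. All diffeomorphisms below are the identity plus a periodic map, and they act on vector fields by $\Phi^*Y=(D\Phi)^{-1}\,Y\circ\Phi$. The \emph{linearization problem} asks for a diffeomorphism $\Phi$ and a constant vector $\alpha$ such that
\begin{equation}\label{eq_conj}
\Phi^*(\omega+f)=\alpha .
\end{equation}
The orbits are then the curves $t\mapsto\Phi(\theta+t\alpha)$. A vector $\alpha$ is \emph{Diophantine} with exponent $\tau$ if $|k\cdot\alpha|\ge\gamma|k|^{-\tau}$ for some $\gamma>0$ and all $k\in\Z^d\setminus\{0\}$. Necessarily $\tau\ge d-1$, and almost every vector is Diophantine with every exponent $\tau>d-1$.

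This is a basic model problem of KAM theory. It was solved for small analytic $f$ by Arnold \cite{Arn61} and for finitely differentiable $f$ by Moser \cite{Mos66}. Their theorem is used in two forms. In the first, a Diophantine $\alpha$ is prescribed and $\omega$ is one of the unknowns; the difference $\alpha-\omega$ is called the modifying term. In the second, $f$ is fixed and one concludes that \eqref{eq_conj} is solvable for all $\omega$ outside a set of small measure. It is the second form which says that quasi-periodic motion is typical. For statements of this type in finite smoothness see \cite{Her77} for circle maps and \cite{Pos82} for Hamiltonian systems.

The smoothness needed in the first form is well understood. The natural count is $\tau+1\ge d$ derivatives, and Herman's counterexamples show that $C^{d-\eps}$ is not enough; see the accounts in \cite{Pos21,TL26}. P\"oschel \cite{Pos21} proved that $\tau+1$ derivatives in a strong $L^2$ sense suffice, which covers $H^s$ for $s>\tau+1$. His spaces are studied further by Tong and Li \cite{TL26}. Paulusch \cite{Pau26} obtains a $C^1$ conjugacy for $\tau=d-1$ and $C^d$ perturbations whose highest derivatives are Dini continuous. Less smoothness is enough if the Fourier spectrum of $f$ is lacunary \cite{Lac26}.

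As far as we know, the second form has always been deduced from estimates for an individual Diophantine vector, and so for general perturbations it has required at least $d$ derivatives. Counterexamples for a prescribed frequency do not show that this is necessary, since they leave open whether a single rough perturbation can spoil a large set of frequencies. The optimal regularity in the second form is the subject of this article.

\subsection{Main results}

Let $\B$ be the closed unit ball of $\R^d$, and let $\|f\|_{H^s}^2=\sum_k(1+|k|^2)^s|\hat f(k)|^2$.

\begin{definition}
Let $r\ge1$. A vector field $\omega+f$ is \emph{$C^r$ linearizable} if \eqref{eq_conj} holds with a $C^r$ diffeomorphism $\Phi$ and a Diophantine vector $\alpha$.
\end{definition}

The main theorem asks for nothing beyond the condition under which $H^s$ fields are continuous.

\begin{theorem}\label{thm_main}
Let $d\ge2$, $s>d/2$ and $1<r<1+s-d/2$. There are $\kappa_0,c>0$, depending only on $d,s,r$, with the following property. If $0<\kappa\le\kappa_0$ and $f\in H^s(\T^d;\R^d)$ satisfies $\|f\|_{H^s}\le\kappa$, then there is a measurable set $\Omega\subset\B$ with $|\B\setminus\Omega|\le\kappa^c$ such that $\omega+f$ is $C^r$ linearizable for every $\omega\in\Omega$. The conjugacy satisfies $\|\Phi-\id\|_{C^r}\le\kappa^c$.
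\end{theorem}

In the Sobolev scale this replaces the condition $s>d$ coming from \cite{Pos21} by $s>d/2$. The set $\Omega$ depends on $f$, and nothing is assumed about the Fourier spectrum of $f$. For $s<1+d/2$ the field need not be Lipschitz, so that even the uniqueness of its orbits is part of the conclusion. Part (a) of the next result is the version with a modifying term, and part (b) has no smallness assumption.

\begin{corollary}\label{cor_main}
Let $d,s,r$ be as in Theorem \ref{thm_main}.
\begin{enumerate}
\item[(a)] There are $C,c>0$ such that if $\|f\|_{H^s}\le\kappa$ and $\kappa>0$ is small, then for all $\alpha\in\B$ outside a set of measure $C\kappa^c$ there are $v\in\R^d$ and a $C^r$ diffeomorphism $\Phi$ with $\Phi^*(\alpha+f-v)=\alpha$.
\item[(b)] Let $f\in H^s$ be arbitrary. The proportion of drifts in $\{|\omega|\le\Lambda\}$ for which $\omega+f$ is $C^r$ linearizable tends to $1$ as $\Lambda\to\infty$. For such drifts the equation $\dot x=\omega+f(x)$ has exactly one solution through every point, its flow is uniquely ergodic, and $x(t)-x(0)-t\alpha$ is bounded.
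\end{enumerate}
\end{corollary}

The exponents in Theorem \ref{thm_main} cannot be improved, even if smallness is measured in H\"older norms.

\begin{theorem}\label{thm_sharp}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] There are continuous fields $f$ with arbitrarily small $H^{d/2}$ norm such that $\omega+f$ has a zero for every $\omega\in\B$. In particular $\omega+f$ is $C^1$ linearizable for no $\omega\in\B$.
\item[(b)] Let $s>0$ and $r>\max\{1,1+s-d/2\}$. There are trigonometric polynomials $f_N$ with $\|f_N\|_{C^s}\to0$ such that for almost every $\omega$,
\[
\inf\{\|\Phi^{-1}-\id\|_{C^r}:\ \Phi^*(\omega+f_N)\text{ is constant}\}\to\infty\qquad\text{as }N\to\infty,
\]
where $\inf\emptyset=\infty$.
\end{enumerate}
\end{theorem}

Thus Theorem \ref{thm_main} is false for $H^s$ and for $C^s$ when $s\le d/2$, and it is false for $r>1+s-d/2$. Part (b) disproves the theorem together with its bound on $\Phi$; it does not exclude conjugacies without uniform bounds. We do not decide the endpoint $r=1+s-d/2$.

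We now outline the proof of Theorem \ref{thm_main}, ignoring arbitrarily small powers of the frequency. Let $g$ be the part of $f$ with frequencies of size $N$. To first order one has to solve $\omega\cdot\nabla u=g$, and
\begin{equation}\label{eq_heur}
\|Du\|_\infty\le\Big(\sum_{|k|\sim N}\frac{|k|^2}{|k\cdot\omega|}\Big)^{1/2}\Big(\sum_{|k|\sim N}\frac{|\hat g(k)|^2}{|k\cdot\omega|}\Big)^{1/2}.
\end{equation}
For typical $\omega$ the first factor is $N^{(d+1)/2}$. The second factor can be as large as $N^{(d-1)/2}\|g\|_2$, which accounts for the classical $d$ derivatives. For a fixed $g$ and most $\omega$, however, it is only $N^{-1/2}\|g\|_2$, by the same integration in $\omega$ that proves the velocity averaging lemma \cite{GLPS88}. This suggests the exponent $d/2$.

There are two obstacles. The first is that in an iteration $g$ must be written in coordinates $\Phi_\omega$ that linearize the lower frequencies of $f$. These coordinates depend on $\omega$ irregularly, and the Fourier coefficients of $\Phi_\omega^*g$ might be large exactly where the divisors are small. We rule this out for all families of the following kind. The integer $m$ is large and will be fixed in Section \ref{sec_proofs}.

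\begin{definition}\label{def_straight}
A smooth diffeomorphism $\Phi$ is \emph{$L$-regular}, $L\ge1$, if $\|D\Phi-I\|_\infty\le1/100$ and $\|D^j\Phi\|_\infty\le L^{j-1}$ for $2\le j\le m$. An \emph{$(L,\sigma)$-straightening} of a smooth field $F$ over a set $\Omega\subset\B$ is a family of $L$-regular diffeomorphisms $\Phi_\omega$ and vectors $\alpha_\omega$, $\omega\in\Omega$, such that
\[
\|\Phi_\omega^*(\omega+F)-\alpha_\omega\|_{C^1}\le\sigma .
\]
No continuity or measurability in $\omega$ is assumed.
\end{definition}

Proposition \ref{prop_avg} shows that the averaged bound holds for $\Phi_\omega^*g$ whenever $L\le N^{1-\eps/2}$ and $\sigma\le N^{-d}$. Keeping the coefficients smooth at a scale just below $N$ is the device known as symbol smoothing \cite[Section 13.9]{Tay11}. It lets us treat the transport operator, on a small cube of drifts, as a self-adjoint operator that is monotone in one component of $\omega$. We then apply spectral averaging, a tool from the theory of random Schr\"odinger operators \cite{SW86,CH94}, and repeat the argument on smaller and smaller cubes.

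The second obstacle is that the quadratic errors depend on $\omega$, and they are too large to be handled by worst case small divisor estimates. We measure them in the norm given by the second factor of \eqref{eq_heur}. Such weights are modelled on Bourgain's spaces \cite{Bou93}. In these norms the Lie bracket satisfies a bilinear estimate that needs no averaging (Lemma \ref{lem_norms}), so Newton's method converges. The outer structure of the iteration, in which $f$ is approximated by smooth fields, goes back to Moser \cite{Mos66}; truncated Fourier series and $L^2$ norms are used in this way in \cite{Pos21}.

\subsection{Organization of article}

Section \ref{sec_proofs} derives the main results from the estimates of Section \ref{sec_tech}, which treats averaging over the drift, resonant drifts and the weighted norms. Appendix \ref{sec_app} collects elementary facts on regular diffeomorphisms. Section \ref{sec_tech} and the appendix use only the conventions at the start of Section \ref{sec_proofs}.

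\section{Proofs of the main results}\label{sec_proofs}

The torus carries normalized measure. The \emph{spectrum} of a field $Y$ is the set of $k$ with $\hat Y(k)\neq0$, and $\deg Y$ is the largest $|k|$ in the spectrum. Fields are real unless we say otherwise. We write $\psi_u$ for the time one map of a field $u$, and
\[
\ad_uY=[u,Y]=u\cdot\nabla Y-Y\cdot\nabla u .
\]
Recall that $\Phi^*[u,Y]=[\Phi^*u,\Phi^*Y]$ and $(\Phi\circ\psi)^*=\psi^*\Phi^*$.

Given $d,s,r$, put $\delta=s-d/2$. Fix $\beta\in(r-1,\delta)$ and integers
\[
M\ge s+d+3,\qquad J\ge 16M/\beta,\qquad C_*=3(J+1)^J .
\]
Next take $\eps>0$ small in terms of these numbers, and then an integer $m$ with $\eps(m-1)\ge10M$. All frequency scales $N$ are assumed to exceed a threshold that depends on these choices. Constants $C$ may depend on these choices, but not on $N$, $\omega$ or $f$, and $O(N^{-3M})$ denotes a field with supremum norm at most $CN^{-3M}$.

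\begin{remark}
We write $A\preceq A'$ if $A\le N^{c\eps}A'$ with $c$ depending only on $d,s,r$. This notation absorbs constants and powers of $\log N$. Since $\eps$ is chosen after the finitely many values of $c$ that occur, $A\preceq N^{-\delta}$ implies $A\le N^{-\beta}$, and similarly for other fixed exponents.
\end{remark}

For a scale $N$ we put $K=N^{1+2\eps}$ and $\gamma=N^{1-d-2d\eps}$. A vector $\bar\alpha$ with $|\bar\alpha|\le2$ is \emph{$N$-nonresonant} if
\begin{equation}\label{eq_nonres}
|k\cdot\bar\alpha|\ge\gamma\qquad\text{for }0<|k|\le2K .
\end{equation}
The weight and the \emph{norms of the pair} $(N,\bar\alpha)$ are
\[
\lambda(k)=|k\cdot\bar\alpha|+N^{1-d},\qquad
|u|_+^2=N^{d+1}\sum_k\lambda(k)|\hat u(k)|^2,\qquad
|Y|_-^2=N^{d+1}\sum_k\frac{|\hat Y(k)|^2}{\lambda(k)} .
\]

\begin{proof}[Proof of Theorem \ref{thm_main}]
Define $N_n$, $n\ge0$, by $N_1=\kappa^{-1/(M+2)}$ and $N_{n+1}=N_n^{1+\eps}$. All these scales are large if $\kappa_0$ is small. Let $f_n$ be the part of the Fourier series of $f$ with $|k|\le N_n$. Since $s>d/2$, we have $\|f_n\|_\infty\le C\kappa\le1$ and $f_n\to f$ uniformly.

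We construct measurable sets $\B=\Omega_1\supset\Omega_2\supset\cdots$ and, for $\omega\in\Omega_n$, diffeomorphisms $\Phi_0,\dots,\Phi_n$ and vectors $\alpha_0,\dots,\alpha_n$ with the following properties.
\begin{enumerate}
\item[(i)] For $i\le n$, the family $(\Phi_i,\alpha_i)$ is an $(N_i,N_i^{-M})$-straightening of $f_i$ over $\Omega_n$, and $\|D\Phi_i-I\|_\infty\le\sum_{j<i}N_j^{-\beta/2}$.
\item[(ii)] For $i<n$, $\|\Phi_{i+1}-\Phi_i\|_\infty\le N_i^{-1-\beta}$ and $|\alpha_{i+1}-\alpha_i|\le N_i^{-d-\beta}$.
\item[(iii)] $\Phi_n=\Phi_{n-1}\circ\psi_{u_1}\circ\dots\circ\psi_{u_J}$, where $\deg u_j\le C_*N_n$ and $|u_j|_+\le N_n^{-\beta/2}$ in the norm of the pair $(N_n,\alpha_{n-1})$.
\end{enumerate}
For $n=1$ we take $\Phi_0=\Phi_1=\id$, $\alpha_0=\alpha_1=\omega$ and $u_j=0$. Then (i) holds because $\|f_0\|_{C^1}$ and $\|f_1\|_{C^1}$ are at most $CN_1\kappa\le N_1^{-M}$. Assume (i)--(iii) for some $n\ge1$, and note that (ii) gives $|\alpha_i|\le2$. Put $N=N_n$ and use the norms of the pair $(N,\alpha_{n-1})$.

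\emph{Step 1: removing drifts.} We apply Lemma \ref{lem_res} to the straightening $(\Phi_{n-1},\alpha_{n-1})$, which is possible because $2KN_{n-1}^{-M}\le\gamma$. It shows that $\alpha_{n-1}$ is $N$-nonresonant outside a set of drifts of measure at most
\[
C\sum_{0<|k|\le2K}\frac{\gamma}{|k|}\le C\gamma K^{d-1}=CN^{-2\eps}.
\]

The field $g=f_{n+1}-f_n$ satisfies $\|g\|_2\le N^{-s}$. Split it into at most $C\log N$ complex fields $g_\nu$ with disjoint spectra, the spectrum of $g_\nu$ lying in a ball $B(\xi_\nu,|\xi_\nu|/100)$ with $N\le|\xi_\nu|\le N_{n+1}$. We have $N_{n-1}\le|\xi_\nu|^{1-\eps/2}$ and $N_{n-1}^{-M}\le|\xi_\nu|^{-d}$. Hence Proposition \ref{prop_avg} applies to each $g_\nu$ and the straightening $(\Phi_{n-1},\alpha_{n-1})$. It gives measurable functions $E_\nu$ with
\[
|\Phi_{n-1}^*g_\nu|_-^2\le N^{d+1}E_\nu(\omega),\qquad \sum_\nu\int_\B E_\nu\,\mathrm d\omega\le N^{\eps-1-2s}.
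\]
By Chebyshev's inequality, $\sum_\nu E_\nu\le N^{2\eps-1-2s}$ outside a set of measure $N^{-\eps}$. Removing both exceptional sets, we obtain $\Omega_{n+1}$ with
\begin{equation}\label{eq_loss}
|\Omega_n\setminus\Omega_{n+1}|\le2N^{-\eps},
\end{equation}
on which $\alpha_{n-1}$ is $N$-nonresonant and
\begin{equation}\label{eq_good}
|\Phi_{n-1}^*g|_-\preceq N^{d/2-s}=N^{-\delta}.
\end{equation}
From now on $\omega\in\Omega_{n+1}$ is fixed.

\emph{Step 2: passing to the current coordinates.} By Lemma \ref{lem_loc}, the part of $\Phi_{n-1}^*g$ with $|k|>2N_{n+1}$ is $O(N^{-3M})$. The remaining part satisfies the bound \eqref{eq_good}. We pull it back by $\psi_{u_1},\dots,\psi_{u_J}$ in turn, using (iii) and Lemma \ref{lem_newton}(a). The degree increases by at most $J^2C_*N\le N_{n+1}$ and the norm by at most a factor $2^J$. Thus $\Phi_n^*g$ equals, up to $O(N^{-3M})$, a field of degree at most $3N_{n+1}$ with $|\cdot|_-\preceq N^{-\delta}$.

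Let $R_n=\Phi_n^*(\omega+f_n)-\alpha_n$. By Lemma \ref{lem_smooth} its part with $|k|>N_{n+1}$ is $O(N^{-3M})$. By (i) and Lemma \ref{lem_norms}, the remaining part has $|\cdot|_-\le N^{d-M}\le N^{-\delta}$. Adding the two contributions gives
\[
\Phi_n^*(\omega+f_{n+1})=\alpha_n+G+O(N^{-3M}),\qquad\deg G\le3N_{n+1},\qquad|G|_-\preceq N^{-\delta}.
\]

\emph{Step 3: Newton's method.} We apply Lemma \ref{lem_newton}(b) $J$ times, starting from $\alpha_n+G$. Each application multiplies the degree bound by $J+1$ and the norm bound by $N^{-\beta/4}$. All degrees therefore stay below $C_*N_{n+1}\le K/2$. By Lemma \ref{lem_norms} the total change of the constant term is $\preceq N^{-d-\delta}$. Together with (ii), this keeps the constant term within $N^{-d-\beta/2}$ of $\alpha_{n-1}$, as the lemma requires.

We obtain fields $u_1',\dots,u_J'$ and a vector $\alpha_{n+1}$ with
\begin{equation}\label{eq_newu}
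\deg u_j'\le C_*N_{n+1},\qquad|u_j'|_+\preceq N^{-\delta},\qquad|\alpha_{n+1}-\alpha_n|\le N^{-d-\beta}.
\end{equation}
The last nonconstant term has $|\cdot|_-\le N^{-J\beta/4}\le N^{-4M}$, so it is $O(N^{-3M})$ by Lemma \ref{lem_norms}. Hence $\Phi_{n+1}=\Phi_n\circ\psi_{u_1'}\circ\dots\circ\psi_{u_J'}$ satisfies
\[
R_{n+1}:=\Phi_{n+1}^*(\omega+f_{n+1})-\alpha_{n+1}=O(N^{-3M}).
\]

\emph{Step 4: closing the induction.} Lemma \ref{lem_norms} and \eqref{eq_newu} give $\|u_j'\|_\infty\preceq N^{-1-\delta}$, so $\|u_j'\|_\infty\le N^{-\beta}N_{n+1}^{-1}$. By Lemma \ref{lem_comp}, $\Phi_{n+1}$ is $N_{n+1}$-regular and satisfies the bounds on $D\Phi_{n+1}-I$ and $\Phi_{n+1}-\Phi_n$ in (i) and (ii). Lemma \ref{lem_smooth} gives $\|D^2R_{n+1}\|_\infty\le CN_{n+1}^2$, and by interpolation
\[
\|R_{n+1}\|_{C^1}\le CN^{-3M/2}N_{n+1}\le N_{n+1}^{-M}.
\]
This proves (i) and (ii) for $n+1$. Finally $K|\alpha_n-\alpha_{n-1}|\le N^{1-d}$, so for $|k|\le K$ the weight of the pair $(N_{n+1},\alpha_n)$ is at most $2\lambda(k)$. The norm $|u_j'|_+$ for that pair is therefore still $\preceq N^{-\delta}$, which gives (iii).

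\emph{Step 5: convergence.} Let $\Omega=\bigcap_n\Omega_n$. By \eqref{eq_loss}, $|\B\setminus\Omega|\le CN_1^{-\eps}$. For $\omega\in\Omega$ we interpolate between (ii) and the bound $\|\Phi_{n+1}-\Phi_n\|_{C^m}\le CN_{n+1}^m$ to get
\[
\|\Phi_{n+1}-\Phi_n\|_{C^r}\le CN_n^{(1+\eps)r-(1+\beta)(1-r/m)} .
\]
The exponent is negative, because $r<1+\beta$, $\eps$ is small and $m\ge10M/\eps$. Hence $\Phi_n$ converges in $C^r$ to a map $\Phi$, and $\|\Phi-\id\|_{C^r}$ is bounded by a constant times a negative power of $N_1$. In particular $\Phi$ is a diffeomorphism. Also $\alpha_n$ converges to some $\alpha$, and \eqref{eq_conj} follows from (i).

Given $k\ne0$, let $n\ge1$ be minimal with $|k|\le N_n$. Since $|\alpha-\alpha_{n-1}|\le2N_{n-1}^{-d-\beta}$, \eqref{eq_nonres} gives $|k\cdot\alpha|\ge\frac12N_n^{1-d-2d\eps}$. As $N_n\le\max\{N_1,|k|^{1+\eps}\}$, the vector $\alpha$ is Diophantine. Since $N_1$ is a negative power of $\kappa$, the theorem follows for small $c$ and $\kappa_0$.
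\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Let $\alpha(\omega)$, $\omega\in\Omega$, be given by Theorem \ref{thm_main}. By Lemma \ref{lem_rot} with $\sigma=0$, the map $\omega\mapsto\alpha(\omega)$ is bi-Lipschitz with constants $1\pm C\kappa^c$. Thus $|\alpha(\Omega)|\ge|\B|-C\kappa^c$. Integrating the identity $D\Phi\,\alpha=\omega+f\circ\Phi$ over the torus gives $|\alpha(\omega)-\omega|\le C\kappa$, so $\alpha(\Omega)$ lies in the ball of radius $1+C\kappa$. This proves (a), with $v=\alpha(\omega)-\omega$ and assuming $c\le1$.

For (b), apply Theorem \ref{thm_main} to $f/\Lambda$ and multiply \eqref{eq_conj} by $\Lambda$. If $x(t)$ is any solution, then $\theta(t)=\Phi^{-1}(x(t))$ satisfies $\dot\theta=\alpha$. The remaining claims are therefore inherited from the linear flow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
(a) We use the classical construction of space filling Sobolev maps, due to Cesari; see \cite{MM95}. Let $0\le\phi_0\le1$ be a smooth compactly supported function that equals $1$ near the origin. For $j_0$ large, the function
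\[
\phi(x)=\frac1p\sum_{j=j_0}^{j_0+p-1}\phi_0(2^j(x-x_0))
\]
is supported in a prescribed neighborhood of $x_0$ and equals $1$ near $x_0$. Estimating its Fourier coefficients on dyadic shells gives $\|\phi\|_{H^{d/2}}\le Cp^{-1/2}$.

For each proper dyadic subcube $Q$ of $[-1,1]^d$ let $y_Q$ be its center and $Q'$ its parent. Choose functions $\phi_Q$ as above, inductively, so that cubes of the same generation get disjoint supports, $\phi_{Q'}=1$ near the support of $\phi_Q$ whenever $Q'$ is a proper subcube, and $\sum_Q\|\phi_Q\|_{H^{d/2}}$ is as small as we like. The series $f=\sum_Q(y_Q-y_{Q'})\phi_Q$, summed by generations, converges uniformly and in $H^{d/2}$. Given $y\in[-1,1]^d$, take nested cubes shrinking to $y$. The corresponding supports have a common point, and there $f=y$. Taking $y=-\omega$ proves (a).

(b) In this part $\delta$ is any number with $\max\{0,s-d/2\}<\delta<r-1$. Put $b=N^{-d-\delta}$ and
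\[
f_N=b\,e_1\sum_{0<|k|\le N}c_ke^{ik\cdot x},\qquad c_k=c_{-k}\in\{-1,1\}.
\]
By the Salem--Zygmund inequality \cite[Chapter 6]{Kah85}, the signs can be chosen so that $\|f_N\|_\infty\le CbN^{d/2}(\log N)^{1/2}$. Bernstein's inequality then gives $\|f_N\|_{C^s}\to0$.

Let $\omega$ be Diophantine with every exponent larger than $d-1$. Suppose that along a sequence $N\to\infty$ there are conjugacies with $\Phi^{-1}=\id+w$ and $\|w\|_{C^r}$ bounded. Constants may now depend on $\omega$ and on this bound. The field $f_N+(\omega+f_N)\cdot\nabla w$ is constant. Hence, with $W_j=\sum_{|l|\le jN}|l||\hat w(l)|$,
\begin{equation}\label{eq_coef}
|i(k\cdot\omega)\hat w(k)+\hat f_N(k)|\le bW_{j+1}\qquad\text{for }0<|k|\le jN .
\end{equation}
The numbers $k\cdot\omega$ with $|k|\le jN$ are separated by at least $C_j^{-1}N^{1-d-\delta/4}$. It follows that $\sum_{0<|k|\le jN}|k|/|k\cdot\omega|\le C_jN^{d+\delta/2}$, and \eqref{eq_coef} yields
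\[
W_j\le C_jN^{-\delta/2}(1+W_{j+1}).
\]
We also have $W_j\le C_jN^d$, since $Dw$ is bounded. Iterating the displayed inequality a fixed number of times, larger than $2d/\delta$, shows that $W_2\to0$.

By the pigeonhole principle there is $k$ with $0<|k|\le N$ and $|k\cdot\omega|\le CN^{1-d}$. For this $k$, \eqref{eq_coef} gives $|k\cdot\omega||\hat w(k)|\ge b/2$ when $N$ is large, so $|\hat w(k)|\ge C^{-1}N^{-1-\delta}$. The Diophantine conditions force $|k|\ge N^{1-o(1)}$. Therefore
\[
\|w\|_{C^r}\ge C^{-1}|k|^r|\hat w(k)|\ge N^{r-1-\delta-o(1)}\to\infty,
\]
which is a contradiction.
\end{proof}

\section{Technical results}\label{sec_tech}

\subsection{Averaging over the drift}

The central estimate of the article is the following.

\begin{proposition}\label{prop_avg}
Let $L\le N^{1-\eps/2}$, and let $(\Phi_\omega,\alpha_\omega)$ be an $(L,N^{-d})$-straightening of a smooth field $F$ over $\Omega\subset\B$. Let $g$ be a complex field with spectrum in $B(\xi,N/100)$, where $|\xi|=N$. Then there is a measurable function $E\ge0$ on $\B$ such that
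\[
\sum_k\frac{|\widehat{\Phi_\omega^*g}(k)|^2}{|k\cdot\alpha_\omega|+N^{1-d}}\le E(\omega)\quad\text{for }\omega\in\Omega,
\qquad\int_\B E\,\mathrm d\omega\le N^{\eps-1}\|g\|_2^2 .
\]
\end{proposition}

The proof is divided into three lemmas. The first is the finite dimensional case of spectral averaging \cite{SW86,CH94}.

\begin{lemma}\label{lem_spec}
Let $A,T$ be Hermitian matrices with $T\ge t_0I$, $t_0>0$, and let $\eta>0$. For every vector $W$,
\[
\int_\R\eta^2\|(A+tT-i\eta)^{-1}W\|^2\,\mathrm dt\le\frac{\pi\eta}{t_0}\|W\|^2 .
\]
\end{lemma}

\begin{proof}
The rational function $\phi(t)=\langle(A+tT-i\eta)^{-1}W,W\rangle$ has no poles in $\operatorname{Im}t\le0$, since there the matrix has negative definite imaginary part. At infinity $\phi(t)=t^{-1}\langle T^{-1}W,W\rangle+O(|t|^{-2})$. Deforming the contour to a large semicircle in the lower half plane gives $\int_\R\operatorname{Im}\phi\,\mathrm dt=\pi\langle T^{-1}W,W\rangle$. For real $t$ we have $\operatorname{Im}\phi(t)=\eta\|(A+tT-i\eta)^{-1}W\|^2$.
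\end{proof}

In the rest of this subsection we work under the hypotheses of Proposition \ref{prop_avg}, and fields may be complex. Put $q=\lfloor N^{\eps/2}\rfloor$, so that $qL\le N$. The quantity
\[
\mu_\eta(\omega)=\sum_k\frac{\eta^2}{\eta^2+(k\cdot\alpha_\omega)^2}\,|\widehat{\Phi_\omega^*g}(k)|^2
\]
measures the mass of $\Phi^*_\omega g$ on divisors of size at most $\eta$. We will show that passing from $q\eta$ to $\eta$ reduces it, on average, by a factor comparable to $q$.

Fix $\eta\ge N^{1-d}$ and $\omega_0\in\Omega$, and put $\rho=q\eta/N$. Write $\Phi=\Phi_{\omega_0}$, $\alpha=\alpha_{\omega_0}$, $P=(D\Phi)^{-1}$ and $G=\Phi^*g$. Then $\|P-I\|_\infty\le1/99$ and $\|DP\|_\infty\le CL$. For $z\in\R^d$ the field $Y_z=\alpha+Pz$ represents $\omega_0+z+F$ in the coordinates $\Phi$, up to a small error. Define
\[
\mathcal K(z)=\inf\big\{\eta\|V\|_2+\|G-[Y_z,V]\|_2\ :\ \deg V\le2N\big\}.
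\]
As an infimum of continuous functions, $\mathcal K$ is measurable. The next lemma eliminates the unknown dependence of $\Phi_\omega$ on $\omega$.

\begin{lemma}\label{lem_compare}
If $\omega\in\Omega$ and $|\omega-\omega_0-z|\le\sqrt d\,\eta/N$, then $\mu_\eta(\omega)\le C\mathcal K(z)^2$.
\end{lemma}

\begin{proof}
Let $\Theta=\Phi^{-1}\circ\Phi_\omega$. Then $\Phi_\omega^*=\Theta^*\Phi^*$, the operator $\Theta^*$ is bounded on $L^2$, and $\Theta^{\pm1}$ have first derivatives bounded by $C$ and second derivatives bounded by $CL$. Write $\Theta_*=(\Theta^{-1})^*$ and $R_\omega=\Phi_\omega^*(\omega+F)-\alpha_\omega$. We have
\[
\Theta_*\alpha_\omega=\Phi^*(\omega+F)-\Theta_*R_\omega=Y_z+Z,\qquad Z=P(\omega-\omega_0-z)+R_{\omega_0}-\Theta_*R_\omega .
\]
The $C^1$ norms of $R_\omega$ and $R_{\omega_0}$ are at most $N^{-d}\le\eta/N$, and $L\le N$. Hence $\|Z\|_\infty\le C\eta/N$ and $\|DZ\|_\infty\le C\eta$. It follows that $\|[Z,V]\|_2\le C\eta\|V\|_2$ whenever $\deg V\le2N$.

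Since $\Theta^*[Y_z+Z,V]=\alpha_\omega\cdot\nabla(\Theta^*V)$, we may write
\[
\Phi_\omega^*g=\alpha_\omega\cdot\nabla(\Theta^*V)+\Theta^*\big(G-[Y_z,V]-[Z,V]\big).
\]
Now $\mu_\eta(\omega)^{1/2}$ is the $L^2$ norm of $\eta(\eta+\alpha_\omega\cdot\nabla)^{-1}\Phi_\omega^*g$. This Fourier multiplier has norm at most $1$, and its product with $\alpha_\omega\cdot\nabla$ has norm at most $\eta$. Therefore $\mu_\eta(\omega)^{1/2}\le C(\eta\|V\|_2+\|G-[Y_z,V]\|_2)$.
\end{proof}

\begin{lemma}\label{lem_gain}
We have
\[
\int_{|z|\le\sqrt d\,\rho}\mathcal K(z)^2\,\mathrm dz\le C\rho^d\big(q^{-1}\mu_{q\eta}(\omega_0)+N^{-2d}\|g\|_2^2\big).
\]
\end{lemma}

\begin{proof}
Put $a=\mu_{q\eta}(\omega_0)^{1/2}$. Throughout, $|z|\le\sqrt d\,\rho$, so that
\begin{equation}\label{eq_lip}
\|DY_z\|_\infty\le CL\rho\le C\eta .
\end{equation}
Let $\chi$ be the Fourier multiplier with symbol $\chi_0((k-\xi)/N)$, where $\chi_0\in C_0^\infty(B(0,1/5))$ is fixed and equals $1$ on $B(0,1/10)$. It is a convolution with a kernel on $\R^d$ whose first absolute moment is at most $C/N$. Hence its commutator with multiplication by a Lipschitz function $b$ has norm at most $C\|Db\|_\infty/N$ on $L^2$. With \eqref{eq_lip} this gives
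\begin{equation}\label{eq_comm}
\|\chi(Y_z\cdot\nabla V)-Y_z\cdot\nabla\chi V\|_2\le C\eta\|V\|_2\qquad\text{if }\deg V\le2N .
\end{equation}

We construct a competitor for $\mathcal K(z)$ in two stages. Let $G'$ be the part of $G$ with spectrum in $B(\xi,N/10)$. By Lemma \ref{lem_loc}, $\|G-G'\|_2\le N^{-d}\|g\|_2$. Put
\[
V_0=(q\eta+\alpha\cdot\nabla)^{-1}G',\qquad\text{so that}\qquad \chi V_0=V_0,\quad q\eta\|V_0\|_2\le a .
\]
The error of this first approximation is
\[
W(z):=G'-[Y_z,V_0]=q\eta V_0-[Pz,V_0]=W_0+\sum_{i=1}^d\frac{z_i}{\rho}W_i,
\]
where $W_0=q\eta V_0$ and $W_i=-\rho[Pe_i,V_0]$. These $d+1$ fields do not depend on $z$, and $\|W_i\|_2\le Ca$ because $\rho N=q\eta$. Moreover \eqref{eq_lip} and \eqref{eq_comm} give
\begin{equation}\label{eq_out}
\|(1-\chi)W(z)\|_2\le C\eta\|V_0\|_2\le Ca/q .
\end{equation}

The operator $S_z=Y_z\cdot\nabla+\frac12\operatorname{div}Y_z$ is skew-symmetric on $L^2$. By \eqref{eq_lip} it differs from $[Y_z,\,\cdot\,]$ by an operator of norm at most $C\eta$. Let $\Pi$ be the orthogonal projection onto the finite dimensional space of fields with spectrum in $B(\xi,N/5)$, and define in that space
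\[
V_1(z)=(\eta+\Pi S_z\Pi)^{-1}\Pi W(z).
\]
Since $\chi\Pi=\chi$, we have $\chi(\eta+S_z)V_1=\chi W(z)$. Using \eqref{eq_lip} and \eqref{eq_comm} we obtain
\[
\|[Y_z,\chi V_1]-\chi W(z)\|_2\le C\eta\|V_1\|_2 .
\]
The competitor $V=V_0+\chi V_1$ and \eqref{eq_out} now show that
\begin{equation}\label{eq_K}
\mathcal K(z)\le C\big(\eta\|V_1(z)\|_2+a/q+N^{-d}\|g\|_2\big).
\end{equation}

It remains to average $V_1$. On the range of $\Pi$, the operator $A_z=-i\Pi S_z\Pi$ is Hermitian and affine in $z$. Its derivative $T$ in the direction $e=\xi/N$ satisfies
\[
\langle TV,V\rangle=\operatorname{Re}\langle Pe\cdot(-i\nabla)V,V\rangle\ge\Big(\frac45-\frac1{99}\cdot\frac65\Big)N\|V\|_2^2\ge\frac N2\|V\|_2^2 .
\]
Also $\|V_1(z)\|_2\le C\sum_{i=0}^d\|(A_z-i\eta)^{-1}\Pi W_i\|_2$. We apply Lemma \ref{lem_spec} to each $\Pi W_i$ on each line parallel to $e$, and integrate over the lines that meet the ball. The result is
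\[
\int_{|z|\le\sqrt d\,\rho}\eta^2\|V_1(z)\|_2^2\,\mathrm dz\le C\rho^{d-1}\frac\eta N\,a^2=C\rho^d\,\frac{a^2}{q}.
\]
Together with \eqref{eq_K} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_avg}]
Let $\eta_j=Nq^{-j}$, and let $j_*$ be the largest $j$ with $\eta_j\ge N^{1-d}$. Then $j_*\le3d/\eps$. On each half-open cube $Q$ of the grid $q^{-j}\Z^d$ let $E_j$ be the constant $\sup_{Q\cap\Omega}\mu_{\eta_j}$, or $0$ if $Q$ misses $\Omega$. Since $\mu_\eta\le C\|g\|_2^2$, we have $\int_{\R^d}E_0\le C\|g\|_2^2$.

Let $j<j_*$, let $Q$ be a cube of generation $j$, and let $\omega_0\in Q\cap\Omega$. We use the two preceding lemmas with $\eta=\eta_{j+1}$. Then $Q$ has side $\rho$ and its children have side $\eta/N$. Lemma \ref{lem_compare} gives $E_{j+1}(\omega_0+z)\le C\mathcal K(z)^2$ whenever $\omega_0+z\in Q$. Integrating with Lemma \ref{lem_gain} and summing over $Q$ yields
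\[
\int_{\R^d}E_{j+1}\le\frac Cq\int_{\R^d}E_j+CN^{-2d}\|g\|_2^2 .
\]
Since $N^{-2d}\le q^{-j_*}$ and $j_*$ is bounded independently of $N$, we conclude that
\begin{equation}\label{eq_Ej}
\int_{\R^d}E_j\le Cq^{-j}\|g\|_2^2=C\frac{\eta_j}{N}\|g\|_2^2,\qquad0\le j\le j_* .
\end{equation}

Let $x\ge0$ and $y=x+N^{1-d}$. If $y\le N$, there is $j\le j_*$ with $\eta_j/q<y\le\eta_j$, and then
\[
\frac1y\le\frac{2q}{\eta_j}\cdot\frac{\eta_j^2}{\eta_j^2+x^2}.
\]
Otherwise $1/y\le1/N$. The sum in the proposition is therefore bounded by
\[
E=CN^{-1}\|g\|_2^2+\sum_{j\le j_*}\frac{2q}{\eta_j}E_j ,
\]
and \eqref{eq_Ej} gives $\int_\B E\le CqN^{-1}\|g\|_2^2\le N^{\eps-1}\|g\|_2^2$.
\end{proof}

\subsection{Resonant drifts}

Approximate conjugacies close to the identity force $\alpha$ to move with $\omega$.

\begin{lemma}\label{lem_rot}
Let $F$ be continuous, and let $\Phi,\Phi'$ be $C^1$ diffeomorphisms whose derivatives are within $\vartheta\le1/100$ of the identity. Suppose that $\Phi^*(\omega+F)-\alpha$ and $\Phi'^*(\omega'+F)-\alpha'$ have supremum norm at most $\sigma$. Then
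\[
|\alpha-\alpha'-(\omega-\omega')|\le2\vartheta|\omega-\omega'|+3\sigma .
\]
\end{lemma}

\begin{proof}
With $\Theta=\Phi'^{-1}\circ\Phi$ we have $D\Theta\,\Phi^*(\omega+F)=(\Phi'^*(\omega+F))\circ\Theta$. Hence
\[
\big|D\Theta\,\alpha-\alpha'-\big((D\Phi')^{-1}\circ\Theta\big)(\omega-\omega')\big|\le3\sigma
\]
at every point. Integrate over the torus, using that $D\Theta$ has mean $I$.
\end{proof}

\begin{lemma}\label{lem_res}
Let $(\Phi_\omega,\alpha_\omega)$ be an $(L,\sigma)$-straightening over $\Omega\subset\B$, let $k\neq0$, and suppose $|k|\sigma\le\gamma$. Then $\{\omega\in\Omega:|k\cdot\alpha_\omega|\le\gamma\}$ is contained in a measurable set of measure at most $C\gamma/|k|$.
\end{lemma}

\begin{proof}
We may assume that $t=\gamma/|k|\le1$. By Lemma \ref{lem_rot}, two points of the set satisfy
\[
\frac{|k\cdot(\omega-\omega')|}{|k|}\le\frac1{50}|\omega-\omega'|+5t .
\]
Cover $\B$ by $Ct^{1-d}$ tubes of radius $t$ parallel to $k$. The part of the set inside one tube has diameter at most $Ct$, so it lies in a ball of measure $Ct^d$.
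\end{proof}

\subsection{Estimates in the weighted norms}

In this subsection $\bar\alpha$ is $N$-nonresonant and the norms are those of the pair $(N,\bar\alpha)$. No averaging is involved.

\begin{lemma}\label{lem_norms}
If $u$ and $Y$ have degree at most $K/2$, then
\[
\|u\|_\infty\preceq N^{-1}|u|_+,\qquad\|Y\|_\infty\preceq|Y|_-,\qquad|\hat Y(0)|\le N^{-d}|Y|_-,\qquad|Y|_-\le N^d\|Y\|_2,
\]
and
\begin{equation}\label{eq_bracket}
|[u,Y]|_-\preceq|u|_+|Y|_- .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq_nonres} the numbers $k\cdot\bar\alpha$ with $|k|\le K$ are $\gamma$-separated. As in R\"ussmann's estimate \cite{Rus75}, this gives
\[
\Sigma:=\sum_{|k|\le K}\lambda(k)^{-1}\le N^{d-1}+2\sum_{1\le i\le CK^d}\frac1{i\gamma}\preceq N^{d-1}.
\]
Also $\sum_{|k|\le K}\lambda(k)\preceq N^{d+1}$. The first two bounds follow by the Cauchy--Schwarz inequality. The next two follow from $\lambda(k)\ge\lambda(0)=N^{1-d}$.

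For \eqref{eq_bracket}, put $U=\lambda^{1/2}|\hat u|$ and $y=\lambda^{-1/2}|\hat Y|$. The bracket has degree at most $K$, and its Fourier coefficients are bounded by $K|\hat u|*|\hat Y|$. Since $\lambda(l)\le\lambda(k)+\lambda(k-l)$, we have
\[
\lambda(k)^{-1/2}|\hat u(k-l)||\hat Y(l)|\le\big(\lambda(k)^{-1/2}+\lambda(k-l)^{-1/2}\big)U(k-l)\,y(l).
\]
Sum over $l$ and take the $\ell^2$ norm over $|k|\le K$. The first term contributes at most $\Sigma^{1/2}\|U*y\|_{\ell^\infty}$ and the second at most $\|\lambda^{-1/2}U\|_{\ell^1}\|y\|_{\ell^2}$. Both are bounded by $\Sigma^{1/2}\|U\|_{\ell^2}\|y\|_{\ell^2}$. Hence
\[
|[u,Y]|_-\le2K\Sigma^{1/2}N^{-(d+1)/2}|u|_+|Y|_-\preceq|u|_+|Y|_- .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_newton}
\begin{enumerate}
\item[(a)] Suppose $\deg Y+J\deg u\le K/2$, $|u|_+\le N^{-\beta/2}$ and $|Y|_-\le1$. Then $\|(D\psi_u)^{-1}\|_\infty\le2$ and $\psi_u^*Y=Y'+O(N^{-3M})$, where $\deg Y'\le\deg Y+J\deg u$ and $|Y'|_-\le2|Y|_-$.
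\item[(b)] Suppose $|\alpha-\bar\alpha|\le N^{-d-\beta/2}$, $(J+1)\deg G\le K/2$ and $|G|_-\le N^{-\beta}$. Then there is a field $u$ with $\deg u\le\deg G$, $|u|_+\preceq|G|_-$ and $\|(D\psi_u)^{-1}\|_\infty\le2$ such that
\[
\psi_u^*(\alpha+G)=\alpha+\hat G(0)+G'+O(N^{-3M}),
\]
where $\deg G'\le(J+1)\deg G$ and $|G'|_-\le N^{-\beta/4}|G|_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem_norms} and Bernstein's inequality, $\|Du\|_\infty\preceq N^{-\beta/2}$. Hence $\|(D\psi_{tu})^{-1}\|_\infty\le2$ for $0\le t\le1$. Since $\frac{\mathrm d}{\mathrm dt}\psi_{tu}^*Y=\psi_{tu}^*[u,Y]$, Taylor's formula gives
\[
\psi_u^*Y=\sum_{j=0}^{J-1}\frac{\ad_u^jY}{j!}+\int_0^1\frac{(1-t)^{J-1}}{(J-1)!}\,\psi_{tu}^*\ad_u^JY\,\mathrm dt .
\]
By \eqref{eq_bracket}, $|\ad_u^jY|_-\le(\frac14N^{-\beta/4})^j|Y|_-$ for $j\le J$. We take $Y'$ to be the sum. The integral has supremum norm $\preceq N^{-J\beta/4}\le N^{-4M}$.

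(b) We have $K|\alpha-\bar\alpha|\le\gamma/2$. So for $0<|k|\le K$, \eqref{eq_nonres} gives $|k\cdot\alpha|\ge\frac12|k\cdot\bar\alpha|$ and thus $\lambda(k)\preceq|k\cdot\alpha|$. Let $u$ be the mean zero solution of $\alpha\cdot\nabla u=G-\hat G(0)$. It is real and $|u|_+\preceq|G|_-$, so $|u|_+\le N^{-\beta/2}$. The field $H=[u,\alpha]=\hat G(0)-G$ satisfies $|H|_-\le|G|_-$. Expand $\psi_u^*G$ to order $J$ and $\psi_u^*\alpha$ to order $J+1$. The remainders are estimated as in (a), and we get
\[
\psi_u^*(\alpha+G)=\alpha+H+G+\sum_{j=1}^{J-1}\Big(\frac{\ad_u^jG}{j!}+\frac{\ad_u^jH}{(j+1)!}\Big)+O(N^{-3M}).
\]
Here $H+G=\hat G(0)$. The sum is the field $G'$, and its norm is at most $2\sum_{j\ge1}(\frac14N^{-\beta/4})^j|G|_-\le N^{-\beta/4}|G|_-$.
\end{proof}

\appendix

\section{Properties of regular diffeomorphisms}\label{sec_app}

We record three consequences of Definition \ref{def_straight}. The first says that an $L$-regular change of coordinates hardly moves frequencies that are much larger than $L$.

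\begin{lemma}\label{lem_loc}
Let $\Phi$ be $L$-regular with $L\le N^{1-\eps/2}$. If $|\xi|=N$ and the complex field $g$ has spectrum in $B(\xi,N/100)$, then
\[
\sum_{|k-\xi|\ge N/10}|\widehat{\Phi^*g}(k)|\le N^{-4M}\|g\|_2 .
\]
\end{lemma}

\begin{proof}
We have
\[
\widehat{\Phi^*g}(k)=\sum_l\int_{\T^d}e^{i\phi_l(\theta)}(D\Phi(\theta))^{-1}\hat g(l)\,\mathrm d\theta,\qquad\phi_l(\theta)=l\cdot\Phi(\theta)-k\cdot\theta .
\]
Let $\Lambda=|k-\xi|\ge N/10$. For $l$ in the spectrum of $g$ we have $|D\Phi^Tl-\xi|\le N/40$, so $\frac34\Lambda\le|\nabla\phi_l|\le2\Lambda$. Moreover $|D^j\phi_l|\le C\Lambda L^{j-1}$ for $2\le j\le m$, and $|D^j(D\Phi)^{-1}|\le CL^j$ for $j\le m-1$. Integrating by parts $m-1$ times gives
\[
|\widehat{\Phi^*g}(k)|\le C(L/\Lambda)^{m-1}\sum_l|\hat g(l)|\le C(L/\Lambda)^{m-1}N^{d/2}\|g\|_2 .
\]
The sum over $k$ is at most $CN^{3d/2}(L/N)^{m-1}\|g\|_2\le CN^{3d/2-5M}\|g\|_2$, and $M>3d/2$.
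\end{proof}

\begin{lemma}\label{lem_smooth}
Let $\Phi$ be $N$-regular, and let $\deg X\le N$ and $\|X\|_\infty\le2$. Then $\|D^j\Phi^*X\|_\infty\le CN^j$ for $j\le m-1$, and the part of $\Phi^*X$ with $|k|>N^{1+\eps}$ is $O(N^{-3M})$.
\end{lemma}

\begin{proof}
The first claim follows from the chain rule and Bernstein's inequality. It gives $|\widehat{\Phi^*X}(k)|\le C(N/|k|)^{m-1}$ for $k\ne0$. The sum of these bounds over $|k|>N^{1+\eps}$ is at most $CN^{2d-10M}$.
\end{proof}

\begin{lemma}\label{lem_comp}
Let $\Phi$ be $N$-regular with $\|D\Phi-I\|_\infty\le1/200$, and put $N_+=N^{1+\eps}$. Suppose that $\deg u_j\le C_*N_+$ and $\|u_j\|_\infty\le N^{-\beta}N_+^{-1}$ for $1\le j\le J$. Then $\Phi_+=\Phi\circ\psi_{u_1}\circ\dots\circ\psi_{u_J}$ is $N_+$-regular, and
\[
\|\Phi_+-\Phi\|_\infty\le N^{-1-\beta},\qquad\|D\Phi_+-I\|_\infty\le\|D\Phi-I\|_\infty+N^{-\beta/2}.
\]
\end{lemma}

\begin{proof}
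Lift everything to $\R^d$ and rescale maps and fields by $\tilde h(y)=N_+h(y/N_+)$. By Bernstein's inequality, $\|\tilde u_j\|_{C^m}\le CN^{-\beta}$. The composition $\tilde\Psi$ of their time one maps therefore satisfies $\|\tilde\Psi-\id\|_{C^m}\le CN^{-\beta}$. The derivatives of $\tilde\Phi$ of orders $2,\dots,m$ are at most $N^{-\eps}$, and $\|D\tilde\Phi\|_\infty\le2$. By the chain rule, the derivatives of $\tilde\Phi\circ\tilde\Psi$ of orders $2,\dots,m$ are at most $C(N^{-\beta}+N^{-\eps})\le1$. Likewise
\[
\|\tilde\Phi\circ\tilde\Psi-\tilde\Phi\|_\infty\le CN^{-\beta},\qquad\|D(\tilde\Phi\circ\tilde\Psi)-I\|_\infty\le\|D\Phi-I\|_\infty+CN^{-\beta}.
\]
Undoing the rescaling proves the lemma.
\end{proof}

\end{document}
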